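# The continuous multi-type TASEP: dynamics, universality and mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aas and Linusson introduced a distribution of labeled particles on a continuous ring as a limit of stationary distributions of the multi-type TASEP, and asked for a limit of the process itself. We construct it as a triangular system of Brownian motions interacting through local times. It belongs to a one-parameter family which contains the diffusive limit of every multi-type exclusion process with finite range jumps. Continuous multiline queues therefore give the limiting stationary laws of all these processes, integrable or not. We then show that the limit with infinitely many particles governs the mixing of the TASEP with $N$ types on $N$ sites. At time $tN^2$, the total variation distance to equilibrium converges to that of two independent copies of the continuous process. The mixing time is thus asymptotic to a constant times $N^2$, and there is no cutoff.

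## 1. Introduction

Place particles labeled $1,\dots,n$ on a ring with $N$ sites and run the totally asymmetric exclusion process (TASEP), in which smaller labels have priority. As $N\to\infty$ the stationary distribution converges to a law $\Xi_n$ on the continuous ring, studied by Aas and Linusson [1]. They left the construction of a limiting dynamics as a challenge [1, Section 2.1]. We construct this dynamics and meet it in three roles:

1. It solves a simple system of stochastic equations.
2. With one parameter added, it is the limit of all finite range multi-type exclusion processes.
3. For $n=\infty$, it describes how the TASEP on permutations approaches equilibrium.

The stationary distribution of the discrete chain was found by Ferrari and Martin [11] using multiline queues. Martin [19] extended this to nearest neighbor jumps in both directions. The chain on permutations also controls reduced random walks in the affine symmetric group [18, 5]. The correlation conjecture of [1] was treated by Pahuja and de Sarkar [20].

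For *unlabeled* particles on a line, Brownian motions with asymmetric collisions are known to arise from nearest neighbor exclusion [12, 14, 21]. Two particles with skew collisions are studied in [10]. The KPZ scaling on a ring [2] is a different regime from ours.

The closest result on mixing is due to Schmid and Sly [22]. They proved that the TASEP with $k\le N/2$ particles of a single type mixes in time of order $N^2/\sqrt k$. For comparison, symmetric exclusion on a half-filled ring needs time of order $N^2\log N$ [17], and the biased chain on permutations of a segment has cutoff at a time of order $N$ [16].

### 1.1. Results

Fix finitely supported jump rates $p(z)\ge0$, $z\in\mathbb Z\setminus\{0\}$, whose support generates $\mathbb Z$. Choose the unit of time so that $\sum z^2p(z)=1$, and put
$$\beta=\sum_z z\,p(z)\in[-1,1].$$
A particle tries to jump by $z$ at rate $p(z)$. If the target is empty or holds a larger label, the contents of the two sites are exchanged. The TASEP is the case $p(1)=1$. Our particles thus move to the right, which is the mirror image of [1].

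Let $Y_i(s)\in\mathbb Z$ be the lifted position of particle $i$, and set
$$X^N_i(t)=N^{-1}\big(Y_i(N^2t)-\beta N^2t\big).$$
Write $\mathbb T=\mathbb R/\mathbb Z$, with distance $|\cdot|_{\mathbb T}$. The limit equations are
$$X_i(t)=x_i+B_i(t)-\beta\sum_{j<i}\Lambda_{ij}(t),\qquad \Lambda_{ij}(t)=\lim_{\delta\to0}\frac1\delta\int_0^t\mathbf 1\{|X_i-X_j|_{\mathbb T}<\delta\}\,du, \tag{1}$$
where the $B_i$ are independent standard Brownian motions.

**Theorem 1.1.** *For every $n\ge1$ and $\beta\in[-1,1]$ there is a Feller process $X$ on $\mathbb T^n$ with continuous paths and the following properties.*

*(a) Its lift solves (1). If the $x_i$ are distinct in $\mathbb T$, the solution of (1) is strong and pathwise unique.*

*(b) For every $p$ with mean $\beta$ and every $x$, if $X^N(0)\to x$, then $X^N$ converges in law to $X$ started at $x$.*

*(c) Its unique stationary law is the law $\Xi_n^\beta$ of the last row of the continuous multiline queue of Section 2.2. For every $p$ with mean $\beta$, the rescaled stationary distribution of the discrete chain converges to $\Xi_n^\beta$.*

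The case $\beta=1$ answers the question of [1]. Since the first $n$ particles ignore the others, these processes are consistent in $n$ and define a process on $\mathbb T^{\mathbb N}$. For $\beta=1$, let $P_t$ be its transition kernel and $\Xi$ its stationary law.

Now consider the TASEP $(\sigma_s)$ with labels $1,\dots,N$ on $N$ sites. Let $\pi_N$ be its stationary distribution, let $\|\cdot\|$ denote total variation distance, and put
$$d_N(t)=\max_\sigma\big\|\mathbb P_\sigma(\sigma_{N^2t}\in\cdot)-\pi_N\big\|.$$

**Theorem 1.2.** *For every $t>0$,*
$$\lim_{N\to\infty}d_N(t)=\Psi(t):=\max_{x,y\in\mathbb T^{\mathbb N}}\big\|P_t(x,\cdot)\otimes P_t(y,\cdot)-\Xi\otimes\Xi\big\|.$$
*The function $\Psi$ is a continuous, strictly decreasing bijection from $(0,\infty)$ to $(0,1)$, and it decays exponentially. Hence $t_{\rm mix}(\varepsilon)\sim\Psi^{-1}(\varepsilon)N^2$ for every $\varepsilon\in(0,1)$, and there is no cutoff.*

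The two factors come from the smallest and the largest labels. The theorem also shows that the infinite system converges to $\Xi$ in total variation, uniformly in the starting point. This is an effect of the interaction. For $\beta=0$ the particles are independent, and their law is singular to the stationary one at all times.

We prove Theorem 1.1 in Section 3. In Section 4 we use a two-line queue to show that all intermediate labels are forgotten quickly. Theorem 1.2 is proved in Section 5.

## 2. Background and definitions

### 2.1. Multi-type exclusion on a ring

Give empty sites the label $\infty$. To each site $x\in\mathbb Z_N$ and each $z$, attach an independent Poisson clock of rate $p(z)$. When it rings, the smaller of the labels at $x$ and $x+z$ is put at $x+z$, and the larger at $x$. Different initial states are always coupled by using the same clocks.

*Level $k$* of a state is the set of sites with label at most $k$. Each level evolves as an ordinary exclusion process, for which the uniform distribution is stationary. The coupling preserves inclusions between sets and never increases the size of their symmetric difference. Two states are equal exactly when all their levels are equal.

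### 2.2. Multiline queues

Let $\beta\ge0$ and $q=(1-\beta)/(1+\beta)$. For $1\le k\le n$, let row $k$ consist of $k$ uniform points of $\mathbb T$, called boxes, all chosen independently. The box in row 1 has label 1.

Given the labels in row $k$, treat its boxes in order of increasing label. From the current box, list the $K$ unlabeled boxes of row $k+1$ in cyclic order going left. Pass the label to the $j$th of them with probability
$$\frac{q^{j-1}}{1+q+\dots+q^{K-1}}.$$
The box left over gets label $k+1$. We let $\Xi^\beta_n$ be the law of row $n$, and $\Xi_n^{-\beta}$ its mirror image. For $q=0$ this is the construction of [1], reflected.

**Theorem 2.1** (Ferrari–Martin [11], Martin [19]). *Let $p(\pm1)=(1\pm\beta)/2$. The stationary distribution on $\mathbb Z_N$ is the law of the last row of a multiline queue whose rows are independent uniform subsets of sizes $1,\dots,n$. When no two boxes share a column, the labels are assigned by the rule above.*

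Shared columns have vanishing probability as $N\to\infty$. So for this $p$ the stationary distribution converges to $\Xi_n^\beta$.

**Example 2.2.** Let particles jump only to the right, by one or two steps, with $p(1)=p(2)=1/5$. Then $\beta=3/5$. By Theorem 1.1 the limit is the multiline queue with $q=1/4$.

### 2.3. The limit equations

By a solution of (1) we mean a continuous semimartingale in a filtration for which $B$ is a Brownian motion. The difference $X_i-X_j$ has quadratic variation $2t$. Hence $\Lambda_{ij}$ is the sum of its symmetric local times at the integers.

Harrison and Shepp [13] proved the following. If $W$ is a Brownian motion and $L$ denotes the symmetric local time of $D$ at $0$, then for $|\beta|\le1$ the equation $dD=dW-\beta\,dL$ has a unique strong solution. This is skew Brownian motion, and $|D|$ is a reflecting Brownian motion.

**Lemma 2.3.** *Let the $x_i$ be distinct in $\mathbb T$. Until the first time that three particles coincide, every solution of (1) is given by the same measurable adapted function of $x$ and $B$.*

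*Proof.* Suppose that no arc of length $\delta<1$ contains three particles. Pair the particles whose distance is less than $\delta/3$. These pairs are disjoint. Until some particle has moved by $\delta/10$, only paired particles can collide.

During this time, the unpaired particles and the smaller label of each pair follow their own Brownian motions. The difference within a pair solves the Harrison–Shepp equation. So the solution is determined.

Repeat this step. By continuity, the steps cannot accumulate before three particles lie in an arc of length $\delta$. Finally let $\delta\to0$. ∎

## 3. The diffusive limit

In this section $n$ and $p$ are fixed, constants may depend on them, and $N$ is large. Let $R$ be the range of $p$.

### 3.1. Estimates for unlabeled particles

Let $\eta_s$ be the set of occupied sites. Let $V(\eta)$ be the indicator that two points of $\eta$ are within distance $R$.

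**Lemma 3.1.** *The following hold for every initial state.*

*(a) For $s\ge1$, the law of $\eta_s$ has density at most $C\max(1,N^2/s)^{n/2}$ with respect to the uniform law.*

*(b) For $h\le1$, we have $\mathbb E\int_0^{hN^2}V(\eta_s)\,ds\le2+CNh^{2/5}$.*

*Proof.* Use counting measure on $n$-subsets. It is invariant, and the adjoint process has rates $p(-z)$. The Dirichlet form $\mathcal E(f)$ is a constant times $\sum_{x,z}p(z)\|f\circ\tau_{x,x+z}-f\|_2^2$, where $\tau_{x,y}$ exchanges two sites. Each $\tau_{x,x+1}$ is a product of boundedly many nearby exchanges of positive rate. So $\mathcal E$ dominates a multiple of the nearest neighbor form.

Encode $0\le y_1<\dots<y_n<N$ by $z_i=y_i-i+1$, and extend $f$ symmetrically to the cube $\{0,\dots,N-n\}^n$. Every edge of the cube corresponds to a nearest neighbor move. Every state and every move has boundedly many preimages. The Nash inequality for the cube therefore gives
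$$\|f\|_2^{2+4/n}\le C\big(\mathcal E(f)+N^{-2}\|f\|_2^2\big)\|f\|_1^{4/n}.$$
Nash's argument [7] now bounds the $\ell^1\to\ell^2$ norms of the semigroup and its adjoint by $Cs^{-n/4}$ for $s\le N^2$. This proves (a) for $s\le N^2$. The maximum of the density cannot increase afterwards.

In the cube, $V\ne0$ implies that some $z_i\le R$, or that $|z_i-z_j|\le R$ for some $i\ne j$. Each of these sets meets each line in direction $i$ in at most $2R+1$ points. On such a line, $\max f^2\le C(\ell\sum(\nabla f)^2+\ell^{-1}\sum f^2)$ for $1\le\ell\le N$. Hence
$$\sum Vf^2\le C_1\big(\ell\,\mathcal E(f)+\ell^{-1}\|f\|_2^2\big).$$
By the Feynman–Kac bound [15, Appendix 1], the process started from the uniform law satisfies
$$\mathbb E\exp\Big(\frac1{C_1\ell}\int_0^sV\Big)\le e^{s/\ell^2}.$$
Take $\ell=\sqrt s$. With (a) and Jensen's inequality we get, from any initial state,
$$\mathbb E\int_s^{2s}V\le C\sqrt s\,\log(2N^2/s),\qquad1\le s\le N^2.$$
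Summing over $s=2^{-j}hN^2\geq 1$ proves (b). ∎

### 3.2. Limit points

Let $\rho_{ij}$ be the distance on the ring between particles $i$ and $j$. For a function $u$ on $\{1,2,\dots\}$, put
$$A^N_{ij}[u](t)=\frac1N\int_0^{N^2t}u(\rho_{ij}(s))\,ds .$$
A particle $j<i$ at signed offset $d$ from particle $i$ suppresses its jump by $d$. It also displaces particle $i$ by $d$ at rate $p(-d)$. Therefore
$$X_i^N(t)=X^N_i(0)+M^N_i(t)-\sum_{j<i}A^N_{ij}[a](t),\qquad a(d)=d\big(p(d)-p(-d)\big), \tag{2}$$
where the $M_i^N$ are martingales with jumps $O(1/N)$. Note that $a$ is even and $\sum_{d\ge1}a(d)=\beta$.

We have $\langle M_i^N,M_j^N\rangle_t=\delta_{ij}t+O\big(N^{-2}\int_0^{N^2t}V\big)$. By Lemma 3.1(b), $M^N$ converges to a standard Brownian motion, and for every initial state
$$\mathbb E\sup_{t\le h}|X^N(t)-X^N(0)|\le C(h^{2/5}+1/N),\qquad h\le 1. \tag{3}$$
Put $\Lambda^N_{ij}=A_{ij}^N[\mathbf 1_{\{1\}}]$, and assume that $X^N(0)$ converges. By the strong Markov property and Aldous's criterion, $(X^N,M^N,\Lambda^N)$ is tight with continuous limit points. For each limit point $(X,B,\Lambda)$, the process $B$ is a Brownian motion in the joint filtration.

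**Proposition 3.2.** *Every limit point solves (1).*

*Proof.* By Lemma 3.1(b), it is enough to consider increments over an interval $[\varepsilon,t]$ with $\varepsilon>0$. Let constants depend on $\varepsilon$ and $t$. At each time in this interval, Lemma 3.1(a) gives
$$\mathbb P(\rho_{ij}=d)\le \frac CN,\qquad\mathbb P(\rho_{ij}\le d\text{ and a third particle is within $R$ of $i$ or $j$})\le\frac{Cd}{N^2}. \tag{4}$$

Put $\bar p(z)=p(z)+p(-z)$. When no third particle is near and $\rho_{ij}<N/3$, the distance $\rho_{ij}$ jumps from $d$ to $d'$ at rate $\bar p(d'-d)+\bar p(d'+d)$. Let $\mathcal A$ be the generator on $\{1,2,\dots\}$ with these rates. It is symmetric, irreducible and of finite range with bounded rates, hence recurrent. So its bounded harmonic functions are constant. By the Hahn–Banach theorem, the functions $\mathcal AF$ with $F$ finitely supported are dense among the $\ell^1$ functions with sum zero.

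For such an $F$, apply Dynkin's formula to $F(\rho_{ij})/N$. By (4), the martingale and the terms involving a third particle tend to $0$ in $L^1$. Hence so does the increment of $A^N_{ij}[\mathcal AF]$. Also by (4), the increment of $A_{ij}^N[u]$ has $L^1$ norm at most $C\|u\|_1$. It follows that
$$A^N_{ij}[u]-\Big(\sum_d u(d)\Big)\Lambda^N_{ij}\to0\quad\text{for every finitely supported }u. \tag{5}$$
Together with (2), this gives the first equation in (1).

It remains to identify $\Lambda_{ij}$. For small $\delta$, let $f(v)=v-v^2/(2\delta)$ for $v\le\delta$, and $f(v)=\delta/2$ for $v>\delta$. Put $F(d)=Nf(d/N)$. Then
$$\mathcal AF(d)=u_0(d)-\frac1{\delta N}\mathbf 1\{d<\delta N\},$$
up to errors $O(1/(\delta N))$ at boundedly many $d$. Here $u_0$ is $\mathcal A$ applied to the identity function. It is finitely supported. By symmetry of the rates, its sum equals the flux across a distant cut, which is $\sum_{z>0}z^2\bar p(z)=1$.

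Apply Dynkin's formula to $F(\rho_{ij})/N$ again. This function is at most $\delta$. By (4), the martingale has second moment $O(\delta)$, and third particles contribute $O(\delta)$ in $L^1$. Let $N\to\infty$, using (5) and the fact that $|X_i-X_j|_{\mathbb T}$ has a bounded density at each time. We obtain
$$\mathbb E\Big|\Lambda_{ij}(t)-\Lambda_{ij}(\varepsilon)-\frac1\delta\int_\varepsilon^t\mathbf 1\{|X_i-X_j|_{\mathbb T}<\delta\}\,du\Big|\le C\sqrt\delta .$$
Now let $\delta\to0$ and then $\varepsilon\to0$. ∎

**Proposition 3.3.** *In every limit point, almost surely no three particles coincide at any positive time.*

*Proof.* We first exclude four particles. Suppose four particles of $X^N$ lie in an arc of length $\delta$ at some time in $[\varepsilon,T]$, and restart at the first such time. By (3), with probability at least $1/2$ they stay in an arc of length $3\delta$ for a further time $c\delta^{5/2}$. By Lemma 3.1(a), the expected time in $[\varepsilon,T+1]$ spent in such positions is $O(\delta^3)$. So the event has probability $O(\delta^{1/2})$ for large $N$, and the limit has no fourfold collision.

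The coordinates of $X(\varepsilon)$ are almost surely distinct. Suppose there is a first triple collision after $\varepsilon$. Then from some earlier rational time on, the three particles involved stay close together and meet no other particle. So it suffices to treat three isolated particles, up to their first triple collision.

Let $Z_1\le Z_2\le Z_3$ be their ordered positions. At a collision of two particles, the sum of their positions is pushed by $-\beta\,d\Lambda$. By Tanaka's formula, their distance is pushed by $d\Lambda$. So the lower one is pushed by $-\frac{1+\beta}2d\Lambda$ and the upper one by $\frac{1-\beta}2d\Lambda$.

Put $\omega=e^{2\pi \mathrm i/3}$ and
$$\zeta=Z_1+\omega Z_2+\omega^2Z_3=-(Z_2-Z_1)+\omega^2(Z_3-Z_2).$$
This process lives in a sector of angle $\pi/3$. It satisfies $d\zeta=dW+v\,d\ell_1+\omega v\,d\ell_2$, where $W$ is a multiple of complex Brownian motion and $\omega v=(\beta-\mathrm i\sqrt3)/2$. The process $\ell_1$ grows only when $\zeta\in\mathbb R\omega^2$, and $\ell_2$ only when $\zeta\in\mathbb R$.

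In both cases the push divided by $\zeta$ is a real multiple of $\beta-\mathrm i\sqrt3$. Hence, as in Varadhan and Williams [24],
$$\operatorname{Im}\big((\beta+\mathrm i\sqrt3)\log\zeta\big)=\sqrt3\log|\zeta|+\beta\arg\zeta$$
is a continuous local martingale. Being a time-changed Brownian motion, it cannot tend to $-\infty$. So $\zeta$ does not reach $0$. ∎

By Lemma 2.3, we have now shown that for distinct starting points (1) has a unique strong solution, and that $X^N$ converges to it.

### 3.3. Coupling a fixed number of particles

We say that two particles *meet* when a clock joining their sites rings. Consider two states that differ by interchanging the labels $k$ and $k+1$. They continue to differ in exactly this way until these particles meet, and they are equal afterwards.

**Lemma 3.4.** *Let $\varepsilon,\delta>0$. There is $c>0$ such that the following holds for all large $N$. If $|X^N_n(0)-X^N_{n-1}(0)|_{\mathbb T}\le\delta$, then with probability at least $c$ particles $n-1$ and $n$ meet before time $\varepsilon N^2$ and before any $X_i^N$ has moved by $5\delta$.*

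*Proof.* By reflection, assume $\beta\ge0$. By (3) and Lemma 3.1(a), there are $h<\varepsilon/2$ and $\gamma>0$ such that, with probability at least $1/2$, no coordinate moves by $\delta$ before time $h$ and all distances at time $h$ exceed $\gamma$. Restart at time $h$. The last two labels are interchangeable until they meet, so we may assume $0<X^N_n(0)-X_{n-1}^N(0)\le3\delta$.

If the lemma failed, it would fail along a sequence of such states converging to distinct points. Let $X$ be the limit. Choose $t_0<\varepsilon/2$ so that, with positive probability, $X_1,\dots,X_{n-1}$ move less than $\delta$ up to time $t_0$. This event depends only on $B_1,\dots,B_{n-1}$. Independently, with positive probability $B_n<\delta$ on $[0,t_0]$ and $B_n(t_0)<-4\delta$.

Since $X_n\le x_n+B_n$, on both events $X_n$ hits $X_{n-1}$ before $t_0$, having moved less than $4\delta$. No third particle is present, so $\Lambda_{n,n-1}$ increases immediately afterwards.

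Fix $d$ with $\bar p(d)>0$. By weak convergence and (5), with probability bounded below the discrete pair spends time at least $c'N$ at distance $d$ within the stated limits. The probability of doing so without meeting is at most $e^{-\bar p(d)c'N}$. This is a contradiction. ∎

**Proposition 3.5.** *Let $\varepsilon>0$.*

*(a) If the positions of each label in two initial states differ by $o(N)$, then the processes are equal at time $\varepsilon N^2$ with probability tending to 1.*

*(b) There is $c>0$ such that, for large $N$ and any two initial states, the processes are equal at time $\varepsilon N^2$ with probability at least $c$.*

*Proof.* Two $k$-sets that differ by relocating one point are the $k$th levels of two states with $k+1$ particles, which differ by interchanging $k$ and $k+1$. So they coalesce when these particles meet.

(b) Suppose the $k$th levels $S,S'$ differ. Relocate one point of $S\setminus S'$ to $S'\setminus S$. If the resulting set coalesces with $S$, the symmetric difference of $S$ and $S'$ has shrunk. By Lemma 3.4 with $\delta=1$, this happens within time $\varepsilon N^2/n^2$ with probability bounded below. At most $n^2$ such stages are needed.

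(a) The $k$th levels of the two states are joined by at most $k$ relocations, each over a distance $o(N)$. So it suffices to show that, among $m=k+1$ particles, the last two meet with probability tending to 1 if they start at distance $o(N)$.

Suppose their distance is at most $D$, where $D$ is a large integer and $D<N/(20m)$. At least one gap between consecutive particles exceeds $20D$. Change the lengths of all such gaps, keeping them at least $20D$, so that the ring has $20mD$ sites. Particles on opposite sides of these gaps cannot interact until some $Y_i(s)-\beta s$ has moved by $5D$. Until then, the displacements on the two rings can be coupled to agree.

Apply Lemma 3.4 on the new ring with $\delta=1/(20m)$ and $\varepsilon=1$. With probability at least $c$, independent of $D$ and $N$, the pair meets before this exit and before time $(20mD)^2$. Otherwise stop at the earlier of these two times. The distance is then at most $12D$, and we try again with $12D$ in place of $D$. Starting from $D=o(N)$, the number of attempts that fit into time $\varepsilon N^2$ tends to infinity. ∎

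### 3.4. Proof of Theorem 1.1

Let $X^N(0)\to x$, where coordinates may now coincide, and fix $\varepsilon>0$. Compare a limit point with the solution started from a point $y$ with distinct coordinates. By Proposition 3.5(a) and lower semicontinuity of total variation, the distance between their laws on $[\varepsilon,\infty)$, taken modulo 1, tends to $0$ as $y\to x$. So the law of the limit point depends only on $x$ and $\beta$. This proves (a) and (b).

Convergence holds along every convergent sequence of initial states. Hence the Markov property passes to the limit, and the limit is a Feller process that commutes with rotations.

By Proposition 3.5(b), any two of its laws at time 1 are at distance at most $1-c$. So it has a unique stationary law, to which it converges from every starting point. For large $N$ the discrete stationary distribution is likewise unique, and therefore rotation invariant. Its limit points are thus stationary for $X$. Theorem 2.1 identifies the limit for one choice of $p$, and hence for all. This proves (c). ∎

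## 4. Coalescence of many particles

From now on we consider the TASEP. The constants in this section are absolute.

**Theorem 4.1.** *There are $k_0$ and $C_0$ such that, for $k_0\le k\le N/2$, with probability at least $1/2$ all $k$-subsets of $\mathbb Z_N$ have the same image at time $C_0N^2/\sqrt k$.*

This is the time scale found in [22]. We need it for common clocks, because that coupling acts on all levels at once. The proof is guided by the picture of one main shock and one global minimizer for the forced Burgers equation [9].

### 4.1. Heights and duality

A *height function* of a set $\eta\subset\mathbb Z$ is a real function with $h(x-1)-h(x)=\mathbf 1_\eta(x)$. Subsets of $\mathbb Z_N$ are extended periodically. For a $k$-subset, the function $\tilde h(x)=h(x)+kx/N$ is periodic.

A ring of the clock at $x$ replaces $h(x)$ by $\min(h(x-1),h(x+1)+1)$, and likewise at all points of $x+N\mathbb Z$. Let $\Phi$ be the composition of these maps over a time interval. Let $\Phi^*$ use the same rings in reverse order, replacing $g(x)$ by $\max(g(x-1)-1,g(x+1))$. This is a TASEP with jumps to the left.

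For height functions of two $k$-subsets, put $\langle h,g\rangle=\min_y(h(y)-g(y))$. Then
$$\langle\Phi h,g\rangle=\langle h,\Phi^*g\rangle. \tag{6}$$
Indeed, for a single ring at $x$, both sides equal the minimum of $h(y)-g(y)$ over $y\notin x+N\mathbb Z$. This is a form of the symmetry between labels and positions used in [3].

**Lemma 4.2.** *Start from a uniform $l$-subset, where $1\le l<N$. The number $J_l(t)$ of jumps across a given bond satisfies*
$$\mathbb EJ_l(t)=v_lt,\quad v_l=\frac{l(N-l)}{N(N-1)},\qquad\operatorname{Var}J_l(t)\le C\big(l+l^{3/2}t/N^2\big).$$

*Proof.* The mean follows from stationarity. Let $g$ be the height function of an independent uniform $l$-subset, shifted so that $\tilde g$ has average zero. Put $\phi(h)=\mathbb E\langle h,g\rangle$. A similar corrector is used for the KPZ equation in [8].

The map $\Phi^*$ preserves the uniform law and lowers the expected average height at rate $v_l$. So (6) gives $\mathbb E\phi(h_t)=\phi(h_0)+v_lt$ for every $h_0$. Hence $\phi(h_t)-\phi(h_0)-v_lt$ is a martingale. From the uniform law it has stationary increments, so its variance is $\Sigma t$ for some $\Sigma$.

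For a uniform $l$-subset, the maximal inequality for sampling without replacement gives
$$\mathbb E(\max\tilde h-\min\tilde h)^2\le Cl. \tag{7}$$
Thus the martingale differs from $J_l(t)-v_lt$ by $O(\sqrt l)$ in $L^2$, uniformly in $t$. In particular $\Sigma=\lim_{t\to\infty}\operatorname{Var}J_l(t)/t$.

Derrida, Evans and Mukamel [6] showed that the displacement of a tagged particle has variance asymptotic to $\Delta t$, where
$$\Delta=\frac1{2N-2}\binom{2N-2}{2l-1}\binom{N-1}{l-1}^{-2}.$$
Stirling's formula gives $\Delta\le Cl^{-1/2}$. The current differs from $l/N$ times this displacement by an amount bounded in $t$. So $\Sigma=l^2\Delta/N^2\le Cl^{3/2}/N^2$. ∎

### 4.2. Different levels become ordered

**Lemma 4.3.** *Let $1\le r\le l$, $l+2r<N$ and $rt\ge4N^2$. Except on an event of probability at most*
$$C\,\frac{l+l^{3/2}t/N^2}{(r^2t/N^2)^2},$$
*the image at time $t$ of every $l$-subset is contained in the image of every $(l+2r)$-subset.*

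*Proof.* We use the variational coupling of Seppäläinen [23], with periodic clocks. Let $w_x(y)=\max(x-y,0)$, which is a height function of $(-\infty,x]$. Put $G(x,y)=(\Phi w_x)(y)$. The map $\Phi$ commutes with minima and with adding constants. So every integer-valued height function satisfies
$$(\Phi h)(y)=\min_x\big(h(x)+G(x,y)\big). \tag{8}$$

The occupation variable $\xi_x(y)=G(x,y-1)-G(x,y)$ is nondecreasing in $x$, and $G(x+N,y+N)=G(x,y)$. Therefore
$$Q(x,y):=G(x,y)-G(x-N,y)=\sum_{u=y+1}^{y+N}\xi_x(u)$$
is nondecreasing in $x$. It is nonincreasing in $y$, because $Q(x,y-1)-Q(x,y)=\xi_x(y)-\xi_{x-N}(y)$.

Suppose containment fails for an $l$-subset and an $(l+2r)$-subset, with heights $h$ and $h'$. Then some $y\in\{1,\dots,N\}$ is occupied in $\Phi h$ and empty in $\Phi h'$. Let $x$ attain (8) for $h$ at $y$, and let $x'$ attain it for $h'$ at $y-1$. Then $\xi_x(y)=1$ and $\xi_{x'}(y)=0$, so $x'<x$.

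Comparing $x$ with $x-N$, and $x'$ with $x'+N$, gives $Q(x,y)\le l$ and $Q(x'+N,y-1)\ge l+2r$. By monotonicity and periodicity,
$$Q(u,0)\le l\quad\text{for }u\le x-N,\qquad Q(u,0)\ge l+2r\quad\text{for }u\ge x+N.$$

Define $I(j)=\min_u\big(G(u,0)-ju/N\big)$. Moving from $u-N$ to $u$ changes the expression by $Q(u,0)-j$. So for $l\le j\le l+2r$ the minimum is attained with $|u-x|\le2N$. Hence $I(j)+jx/N$ is 2-Lipschitz on this interval, and
$$2I(l+r)-I(l)-I(l+2r)\le4r\le r^2t/N^2. \tag{9}$$
The event (9) does not depend on the two subsets, so it remains to bound its probability.

Apply (8) to a uniform $j$-subset with $h(0)=0$. This gives $|I(j)-J_j(t)|\le\max|\tilde h|$. By (7) and Lemma 4.2,
$$\mathbb E(I(j)-v_jt)^2\le C(l+l^{3/2}t/N^2).$$
Since $(2v_{l+r}-v_l-v_{l+2r})t\ge2r^2t/N^2$, Chebyshev's inequality completes the proof. ∎

### 4.3. Proof of Theorem 4.1

We use the two-line case of the theorem of Ferrari and Martin [11], for jumps to the left. Take independent uniform sets $A$ and $S$ with $|A|<|S|$. Let each point of $A$ in turn claim the first unclaimed point of $S$ weakly to its right. Then the set of claimed points and $S$ form a stationary pair of levels.

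*Choice of constants.* Let $b_1,b_2,b_3$ be independent Brownian bridges, viewed as functions on $\mathbb T$. The functions $b_1-b_2$ and $b_2-b_3$ have unique minimizers, and these are almost surely different. Indeed, a common minimizer would also minimize $b_1-\frac12(b_2+b_3)$. This function is independent of $b_2-b_3$, and its minimizer is uniform.

So there is $\gamma>0$ such that the following has probability at least $0.9$: the points where $b_1-b_2$ is within $\gamma$ of its minimum lie in an arc that contains no point where $b_2-b_3$ is within $\gamma$ of its minimum. Put
$$r=\lceil\gamma\sqrt k/20\rceil,\qquad t=\lambda N^2/\sqrt k.$$
Choose $\lambda$ so large that the bound in Lemma 4.3 is at most $0.1$ for $l=k$ and $l=k-2r$, whenever $k$ is large.

*Three reference sets.* Let $\Phi_1$ and $\Phi_2$ be the maps for $[0,t]$ and $[t,2t]$. Apply $\Phi_1$ to an independent uniform $(k+2r)$-subset, and call the result $H$. Apply $\Phi_2^*$ to an independent stationary pair of levels of sizes $k-2r$ and $k+2r$, and call the result $S^-\subset S$. Represent this pair by a two-line queue with top row $A$.

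Then $H$, $S$ and $A$ are independent and uniform. Let $f_1,f_2,f_3$ be their height functions, vanishing at 0. As $k\to\infty$ with $N\ge 2k$, the functions $\tilde f_i(\lfloor N\,\cdot\rfloor)/\sqrt{k(1-k/N)}$ converge in law to the $b_i$ [4, Theorem 24.1]. So for $k\ge k_0$, with probability at least $0.8$, there is an arc $K$ such that

1. $K$ contains all points where $\tilde f_1-\tilde f_2$ is within $4r$ of its minimum;
2. $K$ contains no point where $\tilde f_2-\tilde f_3$ is within $4r$ of its minimum.

By Lemma 4.3 and its mirror image, with probability at least $0.7$ all $k$-subsets $\eta$ satisfy
$$\Phi_1\eta\subset H,\qquad S^-\subset\Phi_2^*\eta\subset S. \tag{10}$$
Both events hold together with probability at least $1/2$. We show that they imply coalescence.

*Conclusion.* Let $x\in S\setminus S^-$. No point of $A$ passes over the unclaimed point $x$. So $|A\cap(u,x]|<|S\cap(u,x]|$ for $x-N\le u<x$, which says that $(f_2-f_3)(x)<(f_2-f_3)(u)$. Hence $\tilde f_2-\tilde f_3$ is within $4r$ of its minimum at $x$. By property 2, the sets $S^-$ and $S$ agree on $K$.

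Let $h$ and $g$ be height functions of arbitrary $k$-subsets. By (10), the periodic part of $\Phi_1h$ differs from $\tilde f_1$ by a function of oscillation at most $2r$. The same holds for $\Phi_2^*g$ and $\tilde f_2$. By property 1, the minimum of $\Phi_1h-\Phi_2^*g$ is attained in $K$.

Lift $K$ to an interval of $\mathbb Z$. On this interval (10) gives $\Phi_2^*g=f_2+c(g)$ for a constant $c(g)$. By (6),
$$\langle\Phi_2\Phi_1h,g\rangle=\min_K(\Phi_1h-f_2)-c(g).$$
Thus any two final height functions $F,F'$ satisfy $\langle F,g\rangle=\langle F',g\rangle$ for all $g$, after adding a constant to $F'$. Taking $g=F$ gives $F'\ge F$, and taking $g=F'$ gives $F\ge F'$. So all final sets are equal. ∎

## 5. The mixing profile

Let $\sigma$ be a state with labels $1,\dots,N$, and let $\operatorname{pos}(i)$ be the site of label $i$. Record its two ends in their moving frames by $E_t(\sigma)=(x,y)\in\mathbb T^{\mathbb N}\times\mathbb T^{\mathbb N}$, where
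$$x_i=\frac{\operatorname{pos}(i)}N-Nt,\qquad y_i=-\frac{\operatorname{pos}(N+1-i)}N-Nt$$
for $i\le N$, and the other coordinates are 0. Note that $E_t=E_0$ when $Nt$ is an integer. We give this compact space a translation invariant product metric.

Reversing the labels and reflecting the ring preserves the dynamics. So Sections 3 and 4 apply at both ends.

**Lemma 5.1.** *Let $\varepsilon>0$.*

*(a) If the distance between $E_0(\sigma^N)$ and $E_0(\tau^N)$ tends to 0, then the two processes are equal at time $\varepsilon N^2$ with probability tending to 1.*

*(b) There is $c_\varepsilon>0$ such that, for large $N$ and any two initial states, the processes are equal at time $\varepsilon N^2$ with probability at least $c_\varepsilon$.*

*Proof.* Let $n\ge k_0$, and apply Theorem 4.1 on consecutive time intervals. The probability that some level $k$ with $n<k<N-n$ fails to coalesce within time $\varepsilon N^2/2$ is at most
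$$2\sum_{k>n}2^{-\lfloor\varepsilon\sqrt k/(2C_0)\rfloor}.$$
This tends to 0 as $n\to\infty$, uniformly in $N$.

For (a), apply Proposition 3.5(a) to the $n$ remaining levels at each end. For (b), fix $n$ so that the sum is at most $1/2$. Use Proposition 3.5(b) at one end during the first quarter of the time, and at the other end during the second quarter. Use the second half for the middle levels. ∎

**Lemma 5.2.** *Let $t>0$. If $E_0(\sigma^N)\to(x,y)$, then $E_t(\sigma_{N^2t})$ converges in law to $P_t(x,\cdot)\otimes P_t(y,\cdot)$. Under $\pi_N$, the law of $E_t$ converges to $\Xi\otimes\Xi$.*

*Proof.* Consider $n$ coordinates at each end. First suppose that $x_1,\dots,x_n$ are distinct, and likewise $y_1,\dots,y_n$.

The martingales in (2) for the labels $i$ and $N+1-j$ jump together only when these two particles swap. Their lifted difference passes a multiple of $N$ exactly at such swaps, and always upwards. So there are $O(N)$ such swaps in expectation by time $N^2t$, and the covariation is $O(1/N)$. The limiting Brownian motions at the two ends are therefore independent. Hence so are the strong solutions that they drive.

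General $(x,y)$ follow by approximation, using Proposition 3.5(a) at each end.

For an integer $m$ we have $E_m=E_0$. So every limit point of the law of $E_0$ under $\pi_N$ is invariant under $P_m\otimes P_m$. Letting $m\to\infty$ on finitely many coordinates shows that it is $\Xi\otimes\Xi$. Since $\Xi$ is rotation invariant, $E_t$ has the same limit. ∎

**Proposition 5.3.** *Suppose $E_0(\sigma^N)\to(x,y)$, and let $D_N(t)=\|\mathbb P_{\sigma^N}(\sigma_{N^2t}\in\cdot)-\pi_N\|$. If $t_N\to t>0$, then*
$$D_N(t_N)\to\Psi_{x,y}(t):=\|P_t(x,\cdot)\otimes P_t(y,\cdot)-\Xi\otimes\Xi\|.$$

*Proof.* Let $\varepsilon_N\to0$ with $N\varepsilon_N$ a nonnegative integer. By (3), the distance between $E_0(\sigma_{N^2\varepsilon_N})$ and $E_0(\sigma^N)$ tends to 0 in probability. By Lemma 5.1(a), $D_N(u)-D_N(u+\varepsilon_N)\to0$ uniformly in $u\ge t/2$. Since $D_N$ is nonincreasing, it follows that
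$$D_N(t_N)-D_N(t)\to0\quad\text{whenever }t_N\to t. \tag{11}$$

Lemma 5.2 and lower semicontinuity of total variation give $\liminf D_N(t)\ge\Psi_{x,y}(t)$.

For the upper bound, take a maximal coupling of the two limit laws in Lemma 5.2. Each discrete law can be coupled to its limit so that the distance tends to 0 in probability. Gluing these couplings, we couple $\sigma_{N^2t}$ with a state $\tau\sim\pi_N$ so that their images under $E_t$ are at distance $o(1)$ with probability at least $1-\Psi_{x,y}(t)-o(1)$. By translation invariance the same holds for $E_0$.

Lemma 5.1(a) now gives $\limsup D_N(t+\varepsilon)\le\Psi_{x,y}(t)$ for each $\varepsilon>0$. This remains true for some sequence $\varepsilon_N\to0$, and (11) finishes the proof. ∎

*Proof of Theorem 1.2.* Every sequence of states has a subsequence along which $E_0$ converges, and every $(x,y)$ is the limit of some sequence of states. So Proposition 5.3 shows that the maximum defining $\Psi(t)$ is attained, and that $d_N(t_N)\to\Psi(t)$ whenever $t_N\to t>0$. Convergence along all such sequences implies that $\Psi$ is continuous.

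By Lemma 5.1(b),
$$\Psi(\varepsilon)\le1-c_\varepsilon,\qquad\Psi(t+\varepsilon)\le(1-c_\varepsilon)\Psi(t).$$
The first particle is a Brownian motion on $\mathbb T$ and is uniform under $\Xi$. So $\Psi(t)>0$ for all $t$, and $\Psi(t)\to1$ as $t\to0$. Hence $\Psi$ takes values in $(0,1)$, is strictly decreasing, and decays exponentially. The statement about mixing times follows by inversion. ∎

**Open problem:** We have proved Theorem 1.2 only for the TASEP. Does it hold for every $p$ with $\beta\neq0$, with a profile depending only on $\beta$? The main missing ingredient is an analogue of Theorem 4.1, whose proof uses the exact duality (6). We also do not have a closed formula for $\Psi$.
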